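\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf A convergent normal form for Bishop surfaces\\ with a vanishing Bishop invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the two main theorems of Huang and Yin on Bishop surfaces with Bishop invariant zero and finite Moser invariant $s$: the formal normal form, and the convergence of formal equivalences between real analytic surfaces. Both come from one power series equation, whose linear part is inverted by two polynomial divisions. The argument also gives a second normal form, which is always convergent and has $s-2$ free holomorphic functions of one variable. We use no attached disks, no flattening theorem and no hyperbolic geometry.
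\end{abstract}

\section{Introduction and statements of main results}

This paper concerns the local equivalence problem for real surfaces in $\C^2$ at a complex tangent. Bishop [Bis] attached to a non-degenerate complex tangent an invariant $\lambda\in[0,\infty]$. For finite $\lambda$, it is read from an equation
\[
w=z\bar z+\lambda(z^2+\bar z^2)+O(|z|^3).
\]
When $0<\lambda<1/2$, Moser and Webster [MW] classified the real analytic surfaces by means of a pair of involutions on the complexification. These involutions are not available when $\lambda=0$. In that case, Moser [Mos] found that the surface is either formally equivalent to the quadric $w=z\bar z$ or can be written as
\begin{equation}\label{moser}
w=z\bar z+z^s+\bar z^s+O(|z|^{s+1}),\qquad 3\le s<\infty .
\end{equation}
The integer $s$ is the Moser invariant. Since (\ref{moser}) is a condition on a finite jet, it is reached by a polynomial change of coordinates. Huang and Krantz [HK] later proved that a real analytic surface with $\lambda=0$ can be flattened, that is, mapped biholomorphically into $\{\Im w=0\}$.

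The surfaces (\ref{moser}) were classified by Huang and Yin [HY]; see [GS, \S4] for a recent account. Their proof has two separate parts. The formal part follows the infinitesimal automorphisms of the quadric through a multiple induction on the degree, up to the order at which they change the equation. The analytic part starts from the Huang--Krantz theorem. It then uses the Riemann maps of the attached disks, and the hyperbolic geometry of the points where a branch curve meets these disks.

We replace both parts by one computation, which rests on two choices. First, we look for the map from the normal form to the given surface, keep $w$ as an independent variable, and express the mapping property with an unknown multiplier. In the resulting equation no unknown series is substituted into another one, so the estimates involve no derivatives. Second, we grade the unknowns so that the linear part of this equation is bijective in each degree. Formal existence and uniqueness are then immediate. For a suitable choice of normal form, the inverse of the linear part has norm at most $5$ in every degree, and convergence follows.

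We now state the results. The first two are Theorems 1.1 and 1.2 of [HY], in the numbering of the arXiv version. A \emph{formal transformation} is an invertible formal holomorphic map of $(\C^2,0)$. A \emph{rotation} is a map $\sigma_\mu(z,w)=(\mu z,w)$ with $\mu^s=1$.

\begin{theorem}[Huang--Yin]\label{formal}
Every formal Bishop surface with $\lambda=0$ and Moser invariant $s<\infty$ at $0$ is mapped by a formal transformation to a surface
\begin{equation}\label{nf1}
w=z\bar z+2\Re\Big\{z^s+\sum_{k=1}^\infty\sum_{j=2}^{s-1}a_{ks+j}z^{ks+j}\Big\}.
\end{equation}
Any two such transformations differ by a rotation on the left.
\end{theorem}

\begin{theorem}[Huang--Yin]\label{conv}
Every formal equivalence between two real analytic Bishop surfaces with $\lambda=0$ and finite Moser invariant at $0$ is convergent.
\end{theorem}

Theorem \ref{conv} will follow from a convergent normalization, for which we know no earlier reference. It includes the Huang--Krantz flattening theorem for $s<\infty$.

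\begin{theorem}\label{new}
Every real analytic Bishop surface with $\lambda=0$ and Moser invariant $s<\infty$ at $0$ is mapped by a local biholomorphism to a surface
\begin{equation}\label{nf2}
\Im w=0,\qquad w=z\bar z+2\Re\Big\{z^s+\sum_{j=2}^{s-1}\varphi_j(w)z^j\Big\},
\end{equation}
where the $\varphi_j$ are holomorphic near $0$ and $\varphi_j(0)=0$. Any two such maps differ by a rotation on the left.
\end{theorem}

\begin{corollary}\label{class}
Two real analytic Bishop surfaces with $\lambda=0$ and Moser invariant $s<\infty$ are biholomorphic at $0$ if and only if their normal forms (\ref{nf1}) differ by a rotation. The same holds for the normal forms (\ref{nf2}), and every choice of convergent $\varphi_2,\dots,\varphi_{s-1}$ vanishing at $0$ occurs.
\end{corollary}

Several ingredients are borrowed. The weights $1$ and $s-1$ for $z$ and $\bar z$ are an idea of [HY]. The expressions $(1-s)^k$ and $(s-1)\beta-\bar\beta$ below also occur in their computations, and Lemma \ref{linpart} is a version of their Lemma 2.1(ii). Coefficients depending on $w$ appear in the normal form of [MW]. Unknown multipliers and normalization by weights are standard in singularity theory [Ma], [Ar]. Lemma \ref{div} is the classical norm proof of Weierstrass division, as in [GR]. Beyond the starting equation (\ref{moser}) and the implicit function theorem, everything we use is proved below.

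\section{The mapping equation and its linear part}

We write $\zeta$ for $\bar z$, regarded as an independent variable. A third variable $u$ stands for $w$ on surfaces contained in $\{\Im w=0\}$. The symbol $O(m)$ refers to the ordinary degree. For a formal series $A=\sum A_{jlk}z^j\zeta^lu^k$, put
\[
A^*=\sum\overline{A_{jlk}}\,\zeta^jz^lu^k .
\]
For a series $\alpha$ in $u$ alone, we write $\bar\alpha$ for $\alpha^*$. A formal transformation $F=(F_1,F_2)$ maps $\{w=H(z,\bar z)\}$ to $\{w=H'(z,\bar z)\}$ when
\begin{equation}\label{map}
F_2(z,H)=H'(Z,Z^*),\qquad Z=F_1(z,H).
\end{equation}

We call $H$, and the surface that it defines, \emph{prepared} of order $s\ge3$ if
\[
H=z\zeta+O(3),\quad H(z,0)=z^s+O(s+1),\quad H(0,\zeta)=\zeta^s+O(s+1).
\]
The surfaces (\ref{moser}) are prepared. The class is preserved by rotations and by $H\mapsto H^*$. Let $\G$ be the group of formal transformations with linear part of the form $(z+\kappa w,w)$, $\kappa\in\C$.

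\begin{lemma}\label{linpart}
Let $F$ be a formal equivalence between prepared surfaces of orders $s$ and $s'$. Then $s=s'$, and $F=\sigma_\mu\circ G$ for a rotation $\sigma_\mu$ and some $G\in\G$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{linpart}]
The linear terms of (\ref{map}) show that $F$ has linear part $(\mu z+\kappa w,\nu w)$, and $\mu\nu\ne0$ because $F$ is invertible. The coefficient of $z\zeta$ gives $\nu=|\mu|^2$. At $z=0$ we have $Z=O(s)$ and $Z^*=\bar\mu\zeta+O(2)$, so (\ref{map}) becomes
\[
\nu\zeta^s=H'\big(0,\bar\mu\zeta+O(2)\big)+O(s+1).
\]
Hence $s'=s$ and $|\mu|^2=\bar\mu^s$. As $s\ge3$, this forces $\nu=1$ and $\mu^s=1$.
\end{proof}

We treat the two normal forms together. Let $\N$ be either of the following spaces of formal series:
\[
\N_1=\Big\{\sum_{k\ge1}\sum_{j=2}^{s-1}c_{jk}\,z^{ks+j}\Big\},\qquad
\N_2=\Big\{\sum_{k\ge1}\sum_{j=2}^{s-1}c_{jk}\,u^kz^j\Big\}.
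\]
For $\varphi\in\N$, put
\[
\rho_\varphi=z\zeta+z^s+\zeta^s+\varphi+\varphi^*-u .
\]
The equation $\rho_\varphi=0$ has a unique solution $u=H_\varphi(z,\zeta)$ without constant term, and $\rho_\varphi$ is a unit times $u-H_\varphi$. Since $\rho_\varphi^*=\rho_\varphi$, we have $H_\varphi^*=H_\varphi$. The surface $M_\varphi=\{w=H_\varphi(z,\bar z)\}$ is (\ref{nf1}) or (\ref{nf2}), respectively. It is prepared: this is clear for $\N_1$, while for $\N_2$ we have $\varphi+\varphi^*=u\cdot O(2)$ and thus $H_\varphi=(z\zeta+z^s+\zeta^s)(1+O(2))$.

Fix a prepared surface $M=\{w=H(z,\bar z)\}$, and write $G\in\G$ as $(z+f,w+g)$. From now on $f$ and $g$ are regarded as series in $(z,u)$. Apply $*$ to the condition (\ref{map}) that $G$ map $M_\varphi$ to $M$. It then says that $H^*(z+f,\zeta+f^*)-u-g^*$ vanishes at $u=H_\varphi$, that is, is divisible by $\rho_\varphi$. Both this series and $\rho_\varphi$ have linear part $-u$. Therefore $G$ maps $M_\varphi$ to $M$ if and only if
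\begin{equation}\label{main}
H^*(z+f,\zeta+f^*)-u-g^*=(1+q)\rho_\varphi
\end{equation}
for some $q\in\C[[z,\zeta,u]]$ with $q(0)=0$.

We assign the weights
\[
\wt z=1,\qquad \wt\zeta=s-1,\qquad \wt u=s .
\]
The word \emph{homogeneous} always refers to these weights, and $\wt A$ is the least weight of a term of $A$. Since $H^*$ is prepared,
\[
H^*=z\zeta+z^s+E(z,\zeta),\qquad \wt E\ge s+1 .
\]
Write $f=\alpha(u)+\beta(u)z+\gamma(z,u)z^2$. The unknown in (\ref{main}) is
\[
X=(\alpha,\beta,\gamma,g,q,\varphi),
\]
subject to $\alpha(0)=\beta(0)=q(0)=0$, $g=O(2)$ and $\varphi\in\N$. Let $\X_n$ be the space of those $X$ whose entries are homogeneous as follows:
\[
\begin{array}{c|cccccc}
\text{entry}&\alpha&\beta&\gamma&g^*&q&\varphi\\ \hline
\text{weight}&n+s-1&n&n-1&n+s&n&n+s
\end{array}
\]
The conditions imposed on $X$ say exactly that $X=\sum_{n\ge1}X_n$ with $X_n\in\X_n$. For $g$, this is because $1,\zeta,u$ are the only monomials in $(\zeta,u)$ of weight at most $s$.

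Put
\[
P=z\zeta+z^s-u,\qquad D=u+(s-1)z^s .
\]
When expanded, (\ref{main}) reads
\begin{equation}\label{LST}
LX+S(X)+T(X)=0,
\end{equation}
where
\begin{align*}
LX&=(z\zeta+sz^s)(\beta+\gamma z)+\bar\alpha z+\bar\beta z\zeta-g^*-qP-\varphi,\\
S(X)&=E(z+f,\zeta+f^*)+(\zeta+sz^{s-1})\alpha+z\zeta^2\gamma^*-(1+q)(\zeta^s+\varphi^*),\\
T(X)&=ff^*+\sum_{m=2}^s\binom sm z^{s-m}f^m-q\varphi .
\end{align*}
The operator $L$ is real linear and sends $\X_n$ to homogeneous polynomials of weight $n+s$. Substituting $z\zeta=P+u-z^s$, we obtain
\begin{equation}\label{L}
\begin{split}
LX={}&(\beta+\bar\beta+\gamma z-q)P+\big(u(\beta+\bar\beta)-g^*\big)\\
&+z\gamma D+\bar\alpha z-\varphi+\big((s-1)\beta-\bar\beta\big)z^s .
\end{split}
\end{equation}
This formula shows how to invert $L$: divide by $P$, and then by $D$.

To keep track of sizes, define for $\e>0$
\[
\|A\|_\e=\sum|A_{jlk}|\,\e^j(3\e^{s-1})^l\e^{sk}\in[0,\infty],
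\]
\[
|X|_\e=\e^{1-s}\|\alpha\|_\e+\|\beta\|_\e+\e\|\gamma\|_\e+\|q\|_\e+\e^{-s}\big(\|g^*\|_\e+\|\varphi\|_\e\big).
\]
The norm $\|\cdot\|_\e$ is submultiplicative, and both norms are additive over homogeneous components. We have $\|A\|_\e=\e^N\|A\|_1$ when $A$ is homogeneous of weight $N$, and $|X|_\e=\e^n|X|_1$ when $X\in\X_n$.

\begin{lemma}\label{div}
Let $m$ be a constant times a monomial and let $p$ be a polynomial, both homogeneous of weight $s$, with $\|m\|_1\ge\|p\|_1+1$. Every homogeneous polynomial $A$ of weight $N\ge s$ has a unique expression
\[
A=Q(m+p)+r,
\]
where $Q,r$ are homogeneous of weights $N-s,N$ and no term of $r$ is divisible by $m$. Moreover, $\|Q\|_1+\|r\|_1\le\|A\|_1$. The same holds within $\C[z,u]$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{div}]
For any such $Q$ and $r$, the polynomials $Qm$ and $r$ have no monomial in common. Hence
\[
\|Q(m+p)+r\|_1\ge\|Q\|_1\|m\|_1+\|r\|_1-\|Q\|_1\|p\|_1\ge\|Q\|_1+\|r\|_1 .
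\]
So the linear map $(Q,r)\mapsto Q(m+p)+r$ is injective. Its source and target have the same finite dimension, because $(Q,r)\mapsto Qm+r$ is bijective.
\end{proof}

\begin{lemma}\label{inv}
For either choice of $\N$ and each $n\ge1$, the operator $L$ maps $\X_n$ bijectively onto the homogeneous polynomials of weight $n+s$. If $\N=\N_2$, then
\begin{equation}\label{five}
|X|_\e\le5\e^{-s}\|LX\|_\e\qquad\text{for all }X\text{ and all }\e>0 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{inv}]
Let $A$ be homogeneous of weight $n+s$. Apply Lemma \ref{div} with $m=z\zeta$ and $p=z^s-u$, whose norms are $3$ and $2$. The remainder has no term divisible by $z\zeta$, so it has the form $U(\zeta,u)+zB(z,u)$. Next divide $B$ in $\C[z,u]$, with $m=(s-1)z^s$ and $p=u$, whose norms are $s-1\ge2$ and $1$. We get a unique decomposition
\begin{equation}\label{dec}
A=QP+U(\zeta,u)+zV(z,u)D+\sum_{j=1}^sr_j(u)z^j,
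\end{equation}
and it satisfies
\begin{equation}\label{decnorm}
\|Q\|_1+\|U\|_1+\|V\|_1+\sum_{j=1}^s\|r_j\|_1\le\|A\|_1 .
\end{equation}
Each $r_j$ is homogeneous of weight $n+s-j>0$, so $r_j(0)=0$.

Suppose that $\N=\N_2$. By (\ref{L}) and the uniqueness of (\ref{dec}), the equation $LX=A$ is equivalent to
\begin{gather*}
\bar\alpha=r_1,\qquad (s-1)\beta-\bar\beta=r_s,\qquad \gamma=V,\qquad \varphi=-\sum_{j=2}^{s-1}r_jz^j,\\
q=\beta+\bar\beta+\gamma z-Q,\qquad g^*=u(\beta+\bar\beta)-U .
\end{gather*}
The map $\beta\mapsto(s-1)\beta-\bar\beta$ multiplies the real part of each coefficient by $s-2$ and the imaginary part by $s$. Thus there is exactly one solution $X\in\X_n$, and $\|\beta\|_1\le\|r_s\|_1$. Adding the norms of the six entries and using (\ref{decnorm}), we find $|X|_1\le5\|A\|_1$. Now (\ref{five}) follows by homogeneity and summation over $n$.

Suppose that $\N=\N_1$. For $2\le j\le s-1$,
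\[
u^kz^j\equiv(1-s)^kz^{ks+j}\pmod{zD\,\C[z,u]} .
\]
Hence (\ref{dec}) still exists and is unique if the part $\sum_{j=2}^{s-1}r_jz^j$ is replaced by an element of $\N_1$; only $V$ changes. The same formulas, with $-\varphi$ equal to that element, give the unique solution of $LX=A$.
\end{proof}

\section{Formal normal forms, proof of Theorem \ref{formal}}

\begin{theorem}\label{unique}
Let $M$ be a prepared formal surface of order $s$, and let $\N$ be $\N_1$ or $\N_2$. There is exactly one pair $(G,\varphi)\in\G\times\N$ such that $G$ maps $M_\varphi$ to $M$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{unique}]
We must show that (\ref{LST}) has exactly one solution. The operation $*$ raises the weight of $z^ju^k$ by $(s-2)j$. So an element of $\X_n$ satisfies
\[
\wt f\ge n+\wt z,\quad \wt f^*\ge n+\wt\zeta,\quad \wt\gamma^*\ge n-1,\quad \wt\varphi^*>n+s .
\]
Substitute $X=\sum X_n$ into $S$ and $T$, and consider a term of the expansion that contains factors from $X_{n_1},\dots,X_{n_p}$, where $p\ge0$.

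\begin{itemize}
\item In $S(X)$, such a term has weight greater than $s+n_1+\dots+n_p$. For $E(z+f,\zeta+f^*)$, this follows from $\wt E>s$ and the first two inequalities above. For the other summands, note that $(\zeta+sz^{s-1})\alpha$ and $z\zeta^2\gamma^*$ have weight at least $n+2s-2>n+s$ on $\X_n$, and use $\wt\zeta^s>s$ and the last inequality.
\item In $T(X)$, such a term has $p\ge2$ and weight at least $s+n_1+\dots+n_p$.
\end{itemize}

Consequently $R=S+T$ has no terms of weight at most $s$, and its part $[R(X)]_{n+s}$ of weight $n+s$ depends only on $X_1,\dots,X_{n-1}$. Equation (\ref{LST}) is therefore equivalent to the recursion
\begin{equation}\label{rec}
LX_n=-\big[R(X_1+\dots+X_{n-1})\big]_{n+s},\qquad n\ge1 .
\end{equation}
By Lemma \ref{inv}, this has exactly one solution.
\end{proof}

\begin{corollary}\label{rigid}
If $\varphi,\psi$ belong to the same space $\N$, then every formal equivalence from $M_\varphi$ to $M_\psi$ is a rotation.
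\end{corollary}

\begin{proof}[Proof of Corollary \ref{rigid}]
By Lemma \ref{linpart}, the equivalence is $\sigma_\mu\circ G$ with $G\in\G$. Then $G$ maps $M_\varphi$ to $\sigma_\mu^{-1}(M_\psi)=M_\chi$, where $\chi(z,u)=\psi(\mu z,u)\in\N$. Both $(G,\varphi)$ and $(\mathrm{id},\chi)$ satisfy Theorem \ref{unique} for $M=M_\chi$. Hence $G=\mathrm{id}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formal}]
By (\ref{moser}), we may assume that the surface is prepared. Take $\N=\N_1$ in Theorem \ref{unique}. Then $G^{-1}$ maps the surface to (\ref{nf1}). If $F$ and $\widetilde F$ both map it to surfaces of the form (\ref{nf1}), then $\widetilde F\circ F^{-1}$ is a rotation by Corollary \ref{rigid}.
\end{proof}

\begin{remark}
The recursion (\ref{rec}) also shows that $a_N$ in (\ref{nf1}) is a universal polynomial in the coefficients of $H$ of degree at most $N$ and their conjugates. This is the additional fact on which the Baire category argument for generic non-algebraicity in [HY] is based.
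\end{remark}

\section{A convergence argument, proofs of Theorems \ref{conv}, \ref{new} and Corollary \ref{class}}

\begin{theorem}\label{analytic}
If $M$ is real analytic and $\N=\N_2$, then the series $G$ and $\varphi$ in Theorem \ref{unique} converge.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{analytic}]
We write $\|\cdot\|$ for $\|\cdot\|_\e$, and proceed in two steps.

\medskip
\noindent{\bf Step 1.} We show that there are $C,\e_0>0$ such that, for $0<\e\le\e_0$,
\begin{equation}\label{Rest}
|X|_\e\le\sqrt\e\quad\Longrightarrow\quad\|R(X)\|\le C\e^{s+1}.
\end{equation}
Write $E=\sum E_{jl}z^j\zeta^l$. Since $E$ converges, we can choose $\e_0\le1/3$ with $\sum|E_{jl}|(2\e_0)^j(6\e_0^{s-1})^l<\infty$.

The operation $*$ multiplies the norm of $z^ju^k$ by $(3\e^{s-2})^j\le(3\e)^j\le1$. Thus $\|\gamma^*\|\le\|\gamma\|$ and $\|\varphi^*\|\le3\e\|\varphi\|$. Put $\delta=\sqrt\e$ and assume that $|X|_\e\le\delta$. Using $3\e^{s-1}\le\e$, we get
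\begin{align*}
\|f\|&\le\|\alpha\|+\e\big(\|\beta\|+\e\|\gamma\|\big)\le\e\delta,\\
\|f^*\|&\le\|\alpha\|+3\e^{s-1}\big(\|\beta\|+\e\|\gamma\|\big)\le3\e^{s-1}\delta .
\end{align*}
As $\delta\le1$, the four summands of $S(X)$ have norms at most
\[
\sum|E_{jl}|\,2^j6^l\e^{j+(s-1)l},\qquad (s+3)\e^{2s-2},\qquad 9\e^{2s-2},\qquad 2\big(3^s\e^{s(s-1)}+3\e^{s+1}\big).
\]
Every exponent of $\e$ that occurs here is at least $s+1$. Hence $\|S(X)\|\le C_1\e^{s+1}$, with $C_1$ independent of $\e$ and $X$. Finally,
\[
\|T(X)\|\le(3+2^s+1)\e^s\delta^2=(2^s+4)\e^{s+1}.
\]
This proves (\ref{Rest}).

\medskip
\noindent{\bf Step 2.} Fix $\e\le\e_0$ with $5C\e\le\sqrt\e$. Let $X$ be the formal solution, and put $X^{(0)}=0$ and $X^{(n)}=X_1+\dots+X_n$. By (\ref{rec}), $-LX^{(n)}$ is the sum of the terms of $R(X^{(n-1)})$ of weight at most $n+s$. If $|X^{(n-1)}|_\e\le\sqrt\e$, then (\ref{five}) and (\ref{Rest}) give
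\[
|X^{(n)}|_\e\le5\e^{-s}\|R(X^{(n-1)})\|\le5C\e\le\sqrt\e .
\]
By induction this holds for every $n$, so $|X|_\e\le\sqrt\e$. In particular, $f$, $g^*$ and $\varphi$ converge on a polydisk about $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{new}]
After a polynomial change of coordinates, the surface is prepared. The map $G^{-1}$ of Theorem \ref{analytic} takes it to (\ref{nf2}). Uniqueness follows from Corollary \ref{rigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
Let $F:M\to M'$ be a formal equivalence. We may assume that $M$ and $M'$ are prepared, and then they have the same order by Lemma \ref{linpart}. Theorem \ref{analytic} gives biholomorphisms $G:M_\varphi\to M$ and $G':M_\psi\to M'$ with $\varphi,\psi\in\N_2$. By Corollary \ref{rigid}, $G'^{-1}\circ F\circ G$ is a rotation $\sigma_\mu$. Hence $F=G'\circ\sigma_\mu\circ G^{-1}$ is convergent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{class}]
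By Corollary \ref{rigid}, two surfaces are formally equivalent exactly when their normal forms, of either kind, differ by a rotation. By Theorem \ref{conv}, they are then biholomorphic. If $\varphi\in\N_2$ converges, then $M_\varphi$ is real analytic by the implicit function theorem. It is prepared of order $s$, so by Theorem \ref{unique} it is formally equivalent to a surface (\ref{nf1}). Thus it has $\lambda=0$ and Moser invariant $s$.
\end{proof}

\begin{remark}
We make no claim about the convergence of the series in (\ref{nf1}), a question raised in [HY]. The passage from $\N_2$ to $\N_1$ introduces the factors $(1-s)^k$, so (\ref{five}) does not carry over to $\N_1$.
\end{remark}

\end{document}
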